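\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\cov}{Cov}

\title{Quantum diffusion and L\'evy flights at fixed disorder\\
for random operators with long-range hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Anderson model on $\Z^d$, with an arbitrary i.i.d.\ potential, perturbed by Gaussian hopping terms with variances of order $|x-y|^{-d-\alpha}$. The disorder is fixed and no parameter is assumed to be small or large. For $d\ge7$ and $2<\alpha<(d+2)/4$, we prove quantum diffusion in the limit of infinite time. For a typical sample, the position of the particle divided by $\sqrt t$ converges to a mixture of Gaussian laws, and the Kubo formula gives a finite, positive definite diffusion matrix at almost every energy where the density of states is positive. For $\alpha<\min\{2,d/3\}$ and any $d\ge1$, we obtain stable laws instead, with coefficients given exactly by the golden rule. The proof renormalizes the self-energy of the $T$-equation through infinitely many length scales. The self-energy is never computed: Ward's identity takes care of its zero mode, and the remainder is summable over the scales.
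\end{abstract}

\section{Introduction}

\subsection{Transport in a static random environment}

Anderson \cite{And} asked when a quantum particle in a static random environment diffuses. For the nearest-neighbor model on $\Z^d$ with $d\ge3$, diffusion is conjectured to hold for all time at any fixed weak disorder \cite{Sim}. Absolutely continuous spectrum in this regime is the subject of a recent preprint \cite{OAI}, but the spectral type does not determine a law of transport.

The known derivations of diffusion are of two kinds. In the first, the environment is static, and the time is bounded in terms of a small parameter. This includes the weakly disordered Anderson model \cite{ESY,BDH} and random band matrices with a large band width \cite{EK,EKYY,YYY,DY,YY,DYYY}. In the second, the time is unrestricted, but the environment has its own dynamics, such as a Markovian potential \cite{Sch} or a phonon bath \cite{DK}. To our knowledge, a central limit theorem as $t\to\infty$ at fixed disorder has not been proved for any stationary, time-independent random Hamiltonian on $\Z^d$ with independent entries.

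We prove such a theorem for hopping amplitudes that are random and decay like $|x-y|^{-(d+\alpha)/2}$. Counting resonances, as in \cite{And,Lev}, suggests that these models are delocalized at every disorder when $\alpha<d$. In the other direction, hopping that decays faster than $|x-y|^{-d}$ allows localization at strong disorder \cite{AM}. For $d=1$, these are the power-law random band matrices of Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS}, who predicted superdiffusion with a propagator of the form $(\eta+c|p|^\alpha)^{-1}$. For $2<\alpha<d$, the variance profile has a finite second moment, and one expects ordinary diffusion.

The closest rigorous results are the following. Fan, Yang and Yin \cite{FYY} proved lower bounds on the localization lengths of power-law band matrices with a large band width. For a hierarchical version of the model with $\alpha<1/2$, von Soosten and Warzel \cite{vSW} proved continuity of the spectral measures and delocalization of eigenvectors in the bulk.

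\subsection{Quantum diffusion}

\begin{assumption}[The model]\label{ass}
Let $H=A+V+W$ act on $\ell^2(\Z^d)$, where:
\begin{itemize}
\item[(i)] $A$ is deterministic, real symmetric, translation invariant and of finite range;
\item[(ii)] $V$ is a real i.i.d.\ potential with any distribution;
\item[(iii)] $W$ is a centered Gaussian Hermitian matrix, independent of $V$, with
\[
\E W_{xy}W_{x'y'}=s(x-y)\big(\delta_{xy'}\delta_{yx'}+\iota\,\delta_{xx'}\delta_{yy'}\big).
\]
Here $\iota=0$ in the complex case and $\iota=1$ in the real case. The function $s$ is even and, for some constants $\alpha,c_0,C_0>0$,
\[
c_0(1+|x|)^{-d-\alpha}\le s(x)\le C_0(1+|x|)^{-d-\alpha}.
\]
\end{itemize}
\end{assumption}

Thus $A+V$ may be an Anderson model deep in its localized phase, and $W$ may be arbitrarily weak. By Lemma \ref{lem:sa} below, $H$ is almost surely essentially self-adjoint. Let $\mu$ be the spectral measure of $\delta_0$. The measure $\E\mu$ has a bounded density $\rho$, the density of states. We write $G(z)=(H-z)^{-1}$ for $z=E+\ii\eta\in\C_+$. The characteristic function of the position at time $t$, in a given sample, is
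\[
\Phi_t(p):=\sum_x e^{\ii p\cdot x}\,\big|\langle\delta_x,e^{-\ii tH}\delta_0\rangle\big|^2 .
\]

\begin{theorem}[Quantum diffusion]\label{thm:diff}
Suppose Assumption \ref{ass} holds with $d\ge7$ and $2<\alpha<(d+2)/4$. There is a deterministic Borel function $D(E)$, with values in the positive definite symmetric $d\times d$ matrices, such that for every $k\in\R^d$,
\begin{equation}\label{clt}
\lim_{t\to\infty}\E\Big|\Phi_t(k/\sqrt t)-\int e^{-k\cdot D(E)k}\,\mu(\dd E)\Big|=0 .
\end{equation}
Moreover, for almost every $E$ with $\rho(E)>0$, we have the Kubo formula
\begin{equation}\label{kubo}
\lim_{\eta\downarrow0}\ \eta^2\sum_x(k\cdot x)^2\,\E|G_{x0}(E+\ii\eta)|^2=\pi\rho(E)\;k\cdot D(E)k .
\end{equation}
\end{theorem}

No time average is taken in \eqref{clt}. The sample enters the limit only through the energy distribution $\mu$ of the initial state.

\subsection{L\'evy flights}

For $\alpha\le2$ the long jumps dominate, and the limit is explicit. Define
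\[
w(p):=\sum_x s(x)(1-\cos p\cdot x).
\]
As $p\to0$, $w(p)$ is comparable to $|p|^\alpha$ if $\alpha<2$, to $|p|^2\log(1/|p|)$ if $\alpha=2$, and to $|p|^2$ if $\alpha>2$.

\begin{theorem}[L\'evy flights]\label{thm:levy}
Suppose Assumption \ref{ass} holds with $\alpha\le2$ and $\alpha<d/3$. If $p_t\to0$ and $t\,w(p_t)\to\kappa<\infty$ as $t\to\infty$, then
\[
\lim_{t\to\infty}\E\Big|\Phi_t(p_t)-\int e^{-2\pi\rho(E)\kappa}\,\mu(\dd E)\Big|=0 .
\]
\end{theorem}

For example, let $s(x)\sim g|x|^{-d-\alpha}$. If $\alpha<2$, we can take $p_t=kt^{-1/\alpha}$ and
\[
\kappa=g|k|^\alpha\int_{\R^d}(1-\cos y_1)|y|^{-d-\alpha}\dd y .
\]
The limit is then a mixture of $\alpha$-stable laws, as if the particle jumped by $x$ at the rate $2\pi\rho(E)s(x)$. If $\alpha=2$, the limit is a mixture of Gaussian laws on the scale $\sqrt{t\log t}$.

We do not claim that these ranges of $\alpha$ are optimal, and we expect both theorems to hold under the sole restriction $\alpha<d$. Our proof needs the long-range hopping, so the nearest-neighbor conjecture is not addressed. We also do not prove convergence of the total mean square displacement divided by $t$, which would require bounds on $D(E)$ where $\rho(E)$ is small.

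\subsection{$T$-equation and self-energy renormalization}

Both theorems follow from a statement at fixed energy. With $G=G(z)$, define
\[
m:=\E G_{00},\qquad f(p):=\sum_xe^{\ii p\cdot x}|G_{x0}|^2,\qquad \wh T(p):=\E f(p).
\]
Ward's identity gives $\wh T(0)=\im m/\eta$. Hence, wherever $\wh T(p)>0$, we can write
\begin{equation}\label{psi}
\frac1{\wh T(p)}=\frac{\eta}{\im m}+\psi(p),\qquad \psi(p):=\frac1{\wh T(p)}-\frac1{\wh T(0)} .
\end{equation}

\begin{theorem}[Renormalized propagator]\label{thm:T}
Suppose Assumption \ref{ass} holds with $\alpha<\min\{d/3,(d+2)/4\}$. For almost every $E$ with $\rho(E)>0$ and every $K\ge1$, the following statements hold as $\eta\downarrow0$ and $p\to0$ subject to $w(p)\le K\eta$. We eventually have $\wh T(p)>0$, and:
\begin{itemize}
\item[(a)] if $\alpha>2$, there is a positive definite matrix $D(E)$ such that, for $p=hk$ with $k\in\R^d$ fixed and $h\downarrow0$, we have $2\pi\rho(E)\psi(hk)/h^2\to k\cdot D(E)k$;
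\item[(b)] if $\alpha\le2$, then $\psi(p)=(1+o(1))w(p)$;
\item[(c)] in both cases, $\E\big|\eta f(p)-(\im G_{00})\,\wh T(p)/\wh T(0)\big|\to0$.
\end{itemize}
\end{theorem}

The hypothesis on $\alpha$ holds in the settings of both Theorem \ref{thm:diff} and Theorem \ref{thm:levy}.

The main idea comes from the work of Yang, Yau and Yin \cite{YYY} on band matrices. They write the corrections to the $T$-equation as self-energies that are too complicated to evaluate. Comparing the equation with Ward's identity gives them a sum zero property. Together with symmetry, this shows that the corrections renormalize the diffusion constant and do not create a mass. Their expansion is in the inverse band width, and reaches times polynomial in the band width.

Our model has no small parameter, so we apply this idea at each length scale $\ell$. The hopping terms at that scale have total variance $\ell^{-\alpha}$ and connect a site to about $\ell^d$ others. We switch them on in order of increasing $\ell$, and obtain a differential $T$-equation with a self-energy correction $\cE(p)$. Our bound on its contribution to $1/\wh T(p)$ is $\ell^{\alpha-d}$ at scale $\ell$. This does not vanish with $\eta$, and would by itself destroy the diffusion pole. However, Ward's identity fixes $1/\wh T(0)$ exactly, so only the difference between $p$ and $0$ matters. For $\alpha>2$, this difference is at most $|p|^2\ell^{3\alpha-d+\e}$, which is summable over dyadic scales. The jumps at scale $\ell$ add a positive amount $|p|^2\ell^{2-\alpha}$. For large $\ell$ this exceeds all later corrections, and so the diffusion matrix is positive.

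Two further ingredients have precedents. Moving the spectral parameter along characteristics is used at successive scales in \cite{vSW}. Combined with the $T$-equation, it is the basis of \cite{DY,YY}, where the quadratic term of our equation \eqref{Teq} also appears. Concentration by finite-rank resampling is used in \cite{vSW}, among many other places.

In Section \ref{sec:T} we derive the $T$-equation and state the bounds on its self-energy. Section \ref{sec:ren} proves Theorem \ref{thm:T} from these bounds, which are established in Section \ref{sec:self}. Section \ref{sec:main} passes from the resolvent to the unitary evolution.

\section{The $T$-equation}\label{sec:T}

From now on we assume $\alpha<\min\{d/3,(d+2)/4\}$. We fix $\e>0$ so small that
\begin{equation}\label{nu}
\nu:=d-3\alpha-2\e>\max\{0,\alpha-2\}.
\end{equation}

\subsection{Covariant operators}

A random matrix $F$ is \emph{covariant} if it is a measurable function of the disorder, and translating the disorder translates the indices of $F$. On covariant operators with a deterministic norm bound, $\tau(F):=\E F_{00}$ satisfies $\tau(FF')=\tau(F'F)$ by stationarity. We write $\|F\|_\tau:=\tau(F^*F)^{1/2}$, and use $\|\cdot\|$ and $\|\cdot\|_1$ for the operator and trace norms. Let $U_p$ be multiplication by $e^{\ii p\cdot x}$. If $F$ is covariant, so is $F_p:=U_p^*FU_p$.

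\begin{lemma}\label{lem:sa}
Almost surely, $H$ is essentially self-adjoint on the finitely supported vectors. The same holds if $s$ is replaced by any smaller even nonnegative function. The measure $\E\mu$ has a bounded density.
\end{lemma}

\begin{proof}
The projection $\Pi$ onto $\ker(H^*\mp\ii)$ is covariant. The equation $H^*\Pi\delta_0=\pm\ii\Pi\delta_0$ gives $\pm\Pi_{00}=\im\sum_{y\ne0}H_{0y}\Pi_{y0}$. This series converges absolutely in $L^1$, since $\E\sum_{y\ne0}|H_{0y}|^2<\infty$. By stationarity, the terms $y$ and $-y$ have conjugate expectations. Hence $\E\Pi_{00}=0$, and so $\Pi=0$.

The last claim is Wegner's estimate. We have $G_{00}=(W_{00}-\Sigma)^{-1}$ with $\Sigma\in\C_+$ independent of $W_{00}$. So $\E\im G_{00}$ is at most $\pi$ times the maximum of the density of $W_{00}$.
\end{proof}

\subsection{The flow}

For $\lambda\ge0$, let $H_\lambda=A+V+W_\lambda$, where $W_\lambda$ has the variance profile $(s-\lambda)_+$. We couple these operators by running independent Brownian motions, one for each unordered pair $\{x,y\}$, up to the times $(s(x-y)-\lambda)_+$. Thus $H_0=H$, and $W_\lambda$ is a martingale as $\lambda$ \emph{decreases}. We write $\partial:=-\dd/\dd\lambda$. The variance grows at the rate $\chi(x)\equiv\chi_\lambda(x):=\mathbf 1_{s(x)>\lambda}$. Define
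\[
\wh\chi(p):=\sum_x\chi(x)e^{\ii p\cdot x},\qquad n(\lambda):=\wh\chi(0),\qquad
\sigma(\lambda):=\int_0^\lambda n=\sum_x\min\{s(x),\lambda\}.
\]
We only use small $\lambda$. In terms of the length $\ell:=\lambda^{-1/(d+\alpha)}$, the operator $H_\lambda$ has range at most $L:=C\ell$, and
\begin{equation}\label{scales}
n\asymp\ell^d,\qquad \sigma\asymp\ell^{-\alpha},\qquad
\int_0^\lambda\ell(\lambda')^{a}\,\dd\lambda'\asymp\ell^{a-d-\alpha}\quad\text{for }a<d+\alpha .
\end{equation}

Given $z=E+\ii\eta$, let $z_\lambda$ solve
\begin{equation}\label{char}
z_\lambda=z+\int_0^\lambda n(\lambda')\,\tau\big((H_{\lambda'}-z_{\lambda'})^{-1}\big)\,\dd\lambda' .
\end{equation}
The map $\zeta\mapsto\tau((H_\lambda-\zeta)^{-1})$ is analytic, has positive imaginary part, and is $\eta^{-2}$-Lipschitz on $\{\im\zeta\ge\eta\}$. Since $n$ is integrable, Picard iteration gives a unique solution. We have $\eta_\lambda:=\im z_\lambda\ge\eta$, and $z\mapsto z_\lambda$ is an analytic map from $\C_+$ to $\C_+$.

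In Sections \ref{sec:T}--\ref{sec:self}, $G$ denotes $(H_\lambda-z_\lambda)^{-1}$. We define $m_\lambda$, $f_\lambda$, $\wh T_\lambda$ and $\psi_\lambda$ from this $G$ as before, and often omit the subscript. At $\lambda=0$ we recover the quantities in Theorem \ref{thm:T}. Note that $f(p)=(G_p^*G)_{00}$, and that Ward's identity reads
\begin{equation}\label{ward}
f(0)=\|G\delta_0\|^2=\frac{\im G_{00}}{\eta_\lambda},\qquad \wh T(0)=\|G\|_\tau^2=\frac{\im m_\lambda}{\eta_\lambda}.
\end{equation}
The operator $H_\lambda$ has the same law as its transpose. Together with stationarity, this shows that $\E|G_{x0}|^2$ is even in $x$. Hence $\wh T(p)$ is real and even, and $|\wh T(p)|\le\wh T(0)$.

For covariant $F$, we define the covariant band matrix
\[
\cS_p[F]_{ab}:=\delta_{ab}\sum_c\chi(c-a)e^{\ii p\cdot(c-a)}\big(F_{cc}-\tau(F)\big)+\iota\,\chi(b-a)e^{\ii p\cdot(b-a)}F_{ba}.
\]
The remainder and the \emph{self-energy} are
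\begin{align}
r(p)&:=\big(G_p^*\,\cS_p[G_p^*G]\,G\big)_{00}+\big(G_p^*G\,\cS_0[G]\,G\big)_{00}+\overline{\big(G_{-p}^*G\,\cS_0[G]\,G\big)_{00}},\label{rdef}\\
\cE(p)&:=\E r(p)=\tau\big(\cS_p[G_p^*G]\,GG_p^*\big)+\tau\big(\cS_0[G]\,GG_p^*G\big)+\overline{\tau\big(\cS_0[G]\,GG_{-p}^*G\big)}.\label{Edef}
\end{align}

\begin{lemma}[$T$-equation]\label{lem:Teq}
The functions $m_\lambda$ and $\wh T_\lambda(p)$ are absolutely continuous up to $\lambda=0$. For almost every $\lambda$,
\begin{equation}\label{Teq}
\partial m=\tau\big(\cS_0[G]G^2\big),\qquad \partial\wh T(p)=\wh\chi(p)\wh T(p)^2+\cE(p).
\end{equation}
Moreover, if $u_\lambda$ is deterministic and absolutely continuous on $[0,\bar\lambda]$, then
\begin{equation}\label{ito}
u_0f_0(p)-u_{\bar\lambda}f_{\bar\lambda}(p)=\int_0^{\bar\lambda}\Big[\big(\partial u+u\,\wh\chi(p)\wh T(p)\big)f(p)+u\,r(p)\Big]\dd\lambda+M,
\end{equation}
where $\E M=0$ and $\E|M|^2\le8\int_0^{\bar\lambda}|u_\lambda|^2\eta_\lambda^{-5}\im m_\lambda\,\dd\lambda$.
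\end{lemma}

\begin{proof}
We first compute formally with It\^o's formula. The derivative of $G$ in the entry $H_{ab}$ is $-G|a\rangle\langle b|G$, and $\partial z_\lambda=-nm$. So the drift of $G$ is $G\cS_0[G]G$, which gives the equation for $m$.

In $f(p)=(G^*U_pG)_{00}$, the drifts of $G$ and $G^*$ give the last two terms of \eqref{rdef}. With $F=G_p^*G$, the covariation of $G^*$ and $G$ is
\[
\sum_{a,b}\chi(a-b)\Big[|G_{b0}|^2e^{\ii p\cdot a}F_{aa}+\iota\,\overline{G_{a0}}\,G_{b0}\,e^{\ii p\cdot b}F_{ba}\Big]
=\wh\chi(p)\wh T(p)f(p)+\big(G_p^*\,\cS_p[F]\,G\big)_{00}.
\]
The derivative of $f(p)$ in $H_{ab}$ is $-\overline{G_{a0}}(G^*U_pG)_{b0}-(G^*U_pG)_{0a}G_{b0}$. The squared moduli of these numbers sum to at most $4\eta_\lambda^{-2}\|G\delta_0\|^4$. So the bracket of the martingale part grows at a rate at most $8\eta_\lambda^{-4}\|G\delta_0\|^2$. With \eqref{ward}, this gives \eqref{ito} and the bound on $M$. Taking $u=1$ and expectations on subintervals gives the equation for $\wh T$.

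To justify the computation, apply it to the restriction of $H_\lambda$ to a finite box, with the same $z_\lambda$. The only change is that the sums over sites are restricted to the box, while the centering terms $nm$ and $\wh\chi\wh T$ are not. As the box increases to $\Z^d$, the resolvents and their adjoints converge strongly, by Lemma \ref{lem:sa}. For each $\lambda>0$, the matrices $\cS$ have bounded range and bounded, convergent entries, so they also converge strongly. All drifts are bounded by $C(\eta)n(\lambda)$, which is integrable. Dominated convergence completes the proof.
\end{proof}

\subsection{Bounds on the self-energy}

The following lemma is proved in Section \ref{sec:self}.

\begin{lemma}[Self-energy bounds]\label{lem:self}
For all small $\lambda>0$ and all $p$,
\begin{equation}\label{b1}
|\tau(\cS_0[G]G^2)|\le C\eta_\lambda^{-3},\qquad|\cE(p)|\le C\eta_\lambda^{-4},\qquad
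\E|r(p)|\le C(n\im m_\lambda)^{1/2}\eta_\lambda^{-7/2}.
\end{equation}
If in addition $\eta_\lambda\ge b\sigma(\lambda)$ for a constant $b>0$, then for $|p|\le1$,
\begin{equation}\label{b2}
\Big|\frac{\cE(p)+\cE(-p)}2-\cE(0)\Big|\le C_b\,\ell^{2\alpha+2\e}\eta_\lambda^{-4}\,w(p),
\qquad \sum_x|x|^4\,\E|G_{x0}|^2\le C_{b,\lambda}.
\end{equation}
\end{lemma}

\section{Proof of Theorem \ref{thm:T}}\label{sec:ren}

An analytic map from $\C_+$ to $\C_+$ has finite boundary values almost everywhere. So for almost every $E$ with $\rho(E)>0$, the following two properties hold as $\eta\downarrow0$:
\begin{itemize}
\item $\im m_0\to\pi\rho(E)$;
\item $z_\lambda$ converges for each $\lambda\in\{1/j:j\in\mathbb N\}$.
\end{itemize}
We fix such an $E$ and put $b:=\pi\rho(E)/2$.

We will integrate the $T$-equation from a small $\bar\lambda=1/j$, with corresponding length $\bar\ell$, down to $\lambda=0$. The limit in Theorem \ref{thm:T} is taken first, and $\bar\lambda\to0$ afterwards. Constants $c,C$ may depend on $E$, but not on $\bar\lambda$, $K$, $\eta$ or $p$.

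\subsection{Step 1: The characteristic}

For small $\eta$ we have $3b/2\le\im m_0\le5b/2$. As long as $\im m\ge b$ on $[0,\lambda]$, equation \eqref{char} gives $\eta_{\lambda'}\ge b\sigma(\lambda')$ there. By \eqref{Teq}, \eqref{b1} and \eqref{scales},
\[
|m_\lambda-m_0|\le C\int_0^\lambda\sigma^{-3}\le C\ell^{2\alpha-d}.
\]
This is less than $b/2$ for small $\lambda$. By continuity, if $\bar\lambda$ is small, then on $[0,\bar\lambda]$ we have
\begin{equation}\label{step1}
b\le\im m_\lambda\le3b,\qquad \eta+b\sigma(\lambda)\le\eta_\lambda\le\eta+3b\sigma(\lambda).
\end{equation}

In particular, $z_{\bar\lambda}$ converges to a point of $\C_+$. Each $\E|G_{x0}|^2$ at $\bar\lambda$ is continuous in the spectral parameter, and the fourth moments are bounded by \eqref{b2}. Hence $\wh T_{\bar\lambda}(p)>0$ for small $p$, and
\begin{equation}\label{init}
0\le\psi_{\bar\lambda}(p)\le C_{\bar\lambda}|p|^2,\qquad \psi_{\bar\lambda}(hk)/h^2\to q_{\bar\lambda}(k)\quad\text{as }\eta,h\downarrow0,
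\end{equation}
where $q_{\bar\lambda}$ is a nonnegative quadratic form.

\subsection{Step 2: Removing the zero mode}

Let $w_\lambda(p):=\sum_x\min\{s(x),\lambda\}(1-\cos p\cdot x)$, so that $\frac{\dd}{\dd\lambda}w_\lambda(p)=n-\wh\chi(p)$.

\begin{lemma}\label{lem:ren}
Fix $K\ge 1$ and a sufficiently small $\bar\lambda=1/j$. If $\eta$ and $|p|$ are small enough and $w(p)\le K\eta$, then $\wh T_\lambda(p)>0$ on $[0,\bar\lambda]$, and
\begin{equation}\label{ren}
\big|\psi_0(p)-\psi_{\bar\lambda}(p)-w_{\bar\lambda}(p)\big|\le C\bar\ell^{-\nu}\big(\psi_{\bar\lambda}(p)+w(p)\big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $p\ne0$. Set
\[
\Psi:=2\big(\psi_{\bar\lambda}(p)+w(p)\big),\qquad\theta_\lambda:=1+\Psi/\eta_\lambda .
\]
Since $|p|^2\le Cw(p)$, we have $\Psi\le C_{\bar\lambda}K\eta$. So $\theta_\lambda$ is bounded uniformly in $\lambda$, $\eta$ and $p$. By \eqref{step1}, $\theta_\lambda\to1$ for each $\lambda>0$. Dominated convergence then shows that, for any fixed integrable $g>0$, eventually
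\begin{equation}\label{theta}
\int_0^{\bar\lambda}\theta_\lambda^2\,g\,\dd\lambda\le2\int_0^{\bar\lambda}g\,\dd\lambda .
\end{equation}

Consider an interval $[\lambda_1,\bar\lambda]$ on which $\wh T(p)>0$ and $\psi(p)\le\Psi$. There $\psi(p)\ge0$, and Ward's identity \eqref{ward} gives
\begin{equation}\label{Tinv}
1/\wh T(0)\le1/\wh T(p)=\eta_\lambda/\im m_\lambda+\psi(p)\le C\theta_\lambda\eta_\lambda .
\end{equation}
We divide \eqref{Teq} by $\wh T(p)^2$ and subtract the same equation at $p=0$. This gives
\[
\partial\psi(p)=n-\wh\chi(p)-\frac{\cE(p)-\cE(0)}{\wh T(p)^2}-\cE(0)\,\psi(p)\Big(\frac1{\wh T(p)}+\frac1{\wh T(0)}\Big).
\]
Since $\wh T$ and $\wh\chi$ are even, \eqref{Teq} shows that $\cE(p)=\cE(-p)$ for almost every $\lambda$. By \eqref{b1}, \eqref{b2}, \eqref{step1} and \eqref{Tinv}, the last two terms are bounded in absolute value by
\[
C\theta_\lambda^2\big(\ell^{2\alpha+2\e}\eta_\lambda^{-2}w(p)+\eta_\lambda^{-3}\Psi\big)\le C\theta_\lambda^2\,\ell^{4\alpha+2\e}\,\Psi .
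\]
Integrating with \eqref{theta} and \eqref{scales}, we obtain
\begin{equation}\label{ren2}
\big|\psi_{\lambda_1}(p)-\psi_{\bar\lambda}(p)-w_{\bar\lambda}(p)+w_{\lambda_1}(p)\big|\le C\bar\ell^{-\nu}\Psi .
\end{equation}
Choose $\bar\lambda$ so that $C\bar\ell^{-\nu}\le1/4$. Then $\psi_{\lambda_1}(p)\le3\Psi/4$. Also, \eqref{Tinv} keeps $\wh T(p)$ away from zero. By continuity, the interval extends to $\lambda_1=0$, and \eqref{ren2} becomes \eqref{ren}.
\end{proof}

\subsection{Step 3: The limiting coefficients}

Suppose first that $\alpha\le2$. For fixed $\bar\lambda$, both $\psi_{\bar\lambda}(p)$ and $w(p)-w_{\bar\lambda}(p)$ are $O(|p|^2)=o(w(p))$. So \eqref{ren} gives $\limsup|\psi_0(p)/w(p)-1|\le C\bar\ell^{-\nu}$. Letting $\bar\lambda\to0$ proves (b).

Now let $\alpha>2$ and $p=hk$. Then
\[
\frac{w_{\bar\lambda}(hk)}{h^2}\to v_{\bar\lambda}(k):=\frac12\sum_x\min\{s(x),\bar\lambda\}(k\cdot x)^2\ \ge\ c\,\bar\ell^{2-\alpha}|k|^2 .
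\]
By \eqref{ren} for a single $\bar\lambda$, the ratio $\psi_0(hk)/h^2$ stays bounded. Let $Q(k)$ be any of its limit points. For all small $\bar\lambda=1/j$, \eqref{init} and \eqref{ren} give
\begin{equation}\label{Q}
|Q(k)-q_{\bar\lambda}(k)-v_{\bar\lambda}(k)|\le C\bar\ell^{-\nu}\big(q_{\bar\lambda}(k)+|k|^2\big).
\end{equation}
It follows that $q_{\bar\lambda}(k)$ stays bounded as $\bar\lambda\to0$, and then that $Q(k)=\lim_{\bar\lambda\to0}(q_{\bar\lambda}+v_{\bar\lambda})(k)$. So the limit point is unique, and $Q$ is a quadratic form. Since $q_{\bar\lambda}\ge0$, \eqref{Q} also gives
\[
Q(k)\ge\big(c\,\bar\ell^{2-\alpha}-C\bar\ell^{-\nu}\big)|k|^2 .
\]
By \eqref{nu}, the coefficient is positive for large $\bar\ell$. This proves (a), with $k\cdot D(E)k:=2\pi\rho(E)Q(k)$.

\subsection{Step 4: Self-averaging}

Put $\Xi_\lambda(p):=f_\lambda(p)/\wh T_\lambda(p)$, and apply \eqref{ito} with $u=1/\wh T(p)$. By \eqref{Teq}, the coefficient of $f(p)$ is $-\cE(p)/\wh T(p)^2$. We also have $\E|f(p)|\le\wh T(0)\le C/\eta_\lambda$. Hence \eqref{b1} and \eqref{Tinv} give
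\[
\E|\Xi_0(p)-\Xi_{\bar\lambda}(p)|\le C\int_0^{\bar\lambda}\theta_\lambda^2\big(\eta_\lambda^{-3}+n^{1/2}\eta_\lambda^{-5/2}\big)\dd\lambda
+C\Big(\int_0^{\bar\lambda}\theta_\lambda^2\eta_\lambda^{-3}\dd\lambda\Big)^{1/2}.
\]
By \eqref{step1}, \eqref{theta} and \eqref{scales}, the right side is eventually at most $C\bar\ell^{(3\alpha-d)/2}$. The same bound holds at $p=0$.

For fixed $\bar\lambda$, the moment bound in \eqref{b2} gives $\E|f_{\bar\lambda}(p)-f_{\bar\lambda}(0)|\le C_{\bar\lambda}|p|$. Therefore $\E|\Xi_{\bar\lambda}(p)-\Xi_{\bar\lambda}(0)|\to0$. Letting $\bar\lambda\to0$, we conclude that $\E|\Xi_0(p)-\Xi_0(0)|\to0$. Multiplying by $\eta\wh T_0(p)\le3b$ and using \eqref{ward} proves (c). \qed

\section{Proof of the self-energy bounds}\label{sec:self}

In this section $\lambda>0$ is fixed, and we abbreviate $H\equiv H_\lambda$, $z\equiv z_\lambda$ and $\eta\equiv\eta_\lambda$.

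\subsection{A covariance estimate}

Order $\Z^d$ lexicographically. The variables $\xi_x:=(V_x,(H_{xy})_{y\succeq x})$ are independent, determine $H$, and have the same law up to translation. Let $F^{(x)}$ be obtained from $F$ by replacing $\xi_x$ with an independent copy. For a covariant matrix $F$ with square integrable entries, define
\[
\mathfrak a(F):=\Big\|\sum_y\big|(F-F^{(0)})_{yy}\big|\Big\|_{L^2(\mathbb P)},\qquad
\tn F:=\mathfrak a(F)+\big(\E\|F\delta_0\|^2\big)^{1/2}.
\]
We use the bilinear covariance $\cov(Y,Y')=\E YY'-\E Y\,\E Y'$.

\begin{lemma}\label{lem:cov}
We have $\sum_y|\cov(F_{yy},F'_{00})|\le\mathfrak a(F)\,\mathfrak a(F')$.
\end{lemma}

\begin{proof}
Let $d_xY:=\E[Y-Y^{(x)}\mid\xi_{x'},\,x'\preceq x]$. The $d_x$ are mutually orthogonal projections in $L^2$. If $Y$ depends on finitely many variables, then $\sum_xd_xY=Y-\E Y$ by telescoping, and this extends to all of $L^2$ by density. The order is translation invariant, so
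\[
\sum_y|\cov(F_{yy},F'_{00})|\le\sum_{x,y}\E|d_xF_{yy}||d_xF'_{00}|
=\E\Big[\sum_y|d_0F_{yy}|\sum_{y'}|d_0F'_{y'y'}|\Big].
\]
The Cauchy--Schwarz and Jensen inequalities finish the proof.
\end{proof}

By the definition of $\cS_p$,
\begin{equation}\label{bil}
\tau(\cS_p[F]F')=\sum_y\chi(y)e^{\ii p\cdot y}\big[\cov(F_{yy},F'_{00})+\iota\,\E F_{y0}F'_{y0}\big].
\end{equation}
By Lemma \ref{lem:cov} and Cauchy--Schwarz,
\begin{equation}\label{bil2}
\sum_y\big[|\cov(F_{yy},F'_{00})|+\E|F_{y0}F'_{y0}|\big]\le\tn F\,\tn{F'} .
\end{equation}
Lemma \ref{lem:cov} with $F'=F^*$ also bounds the variance of $\sum_y\chi(y)e^{\ii p\cdot y}F_{yy}$ by $n\,\mathfrak a(F)^2$. Thus
\begin{equation}\label{Snorm}
\|\cS_p[F]\|_\tau\le n^{1/2}\,\mathfrak a(F)+\|F\|_\tau\le n^{1/2}\,\tn F .
\end{equation}

\begin{proof}[Proof of \eqref{b1}]
The matrix $H^{(0)}-H$ is supported on one row and one column. So
\[
\Delta:=G-G^{(0)}=G(H^{(0)}-H)G^{(0)}
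\]
has rank at most two. Since $\|\Delta\|\le2/\eta$, we get $\|\Delta\|_1\le4/\eta$.

Let $F$ be a product of $i\le3$ factors, each equal to $G$ or $G_p^*$. Telescoping gives $\|F-F^{(0)}\|_1\le C\eta^{-i}$, and hence $\tn F\le C\eta^{-i}$. The first two bounds in \eqref{b1} now follow from \eqref{Edef}, \eqref{bil} and \eqref{bil2}.

Each term of \eqref{rdef} has the form $(F\cS G)_{00}$ or is the conjugate of such a term. We have $\E|(F\cS G)_{00}|\le\|F\|_\tau\|\cS\|_\tau/\eta$. With \eqref{ward} and \eqref{Snorm}, this gives the third bound.
\end{proof}

\subsection{Weighted resolvent estimates}

For \eqref{b2}, a crude bound on the range of $G$ is enough. We use the Combes--Thomas argument \cite{CT} with polynomial weights, which can accommodate the unbounded entries of $H$. Assume $\eta\ge b\sigma(\lambda)$, and define
\[
\gamma:=\max\{\alpha,1+\alpha/2\},\qquad\omega_R(x):=\max\{1,|x|/R\}.
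\]

\begin{lemma}\label{lem:CT}
There is a random $R\ge L$ with $\E R^4\le C_b\ell^{4(\gamma+\e)}$ such that the following holds for $\omega=\omega_R$. If $\mathcal G$ is $G$, $G^{(0)}$ or one of their adjoints, then
\begin{equation}\label{CT}
\|\omega^j\mathcal G\omega^{-j}\|\le2/\eta\quad(j=0,\pm1,\pm2),\qquad \|\omega^2\Delta\omega^2\|_1\le16/\eta .
\end{equation}
\end{lemma}

\begin{proof}
For a deterministic $R\ge L$ and $j\in\{1,2\}$, let $B_j:=\omega_R^jH\omega_R^{-j}-H$. Its entries are $c_{xy}H_{xy}$ with $c_{xy}$ real, and for $|x-y|\le L$,
\[
|c_{xy}|+|c_{yx}|\le C|x-y|/\max\{R,|x|\}.
\]
The potential does not contribute, and the contribution of $A$ has norm at most $C/R$. Split $c$ into its symmetric and antisymmetric parts. The Gaussian contribution then becomes $Y_1+\ii Y_2$, where each $Y_i$ is a Hermitian Gaussian matrix with independent entries. The matrix $\E Y_i^2$ is diagonal, and
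\[
(\E Y_i^2)_{xx}\le\frac{C\varsigma^2}{\max\{R,|x|\}^2},\qquad
\varsigma^2:=\sum_y(s(y)-\lambda)_+|y|^2\le C\ell^{(2-\alpha)_+}\log(2\ell).
\]
The noncommutative Khintchine inequality \cite{Buc} states that $\E\tr Y^q\le C_q\tr(\E Y^2)^{q/2}$ for every finite centered Hermitian Gaussian matrix $Y$ and every even $q$. Applying it in increasing boxes gives $\E\|Y_i\|^q\le C_q\varsigma^qR^{d-q}$ for even $q>d$.

Let $R_0:=C_b\ell^{\gamma+\e}$ with $C_b$ large. Since $(1+\varsigma)/\eta\le C\ell^{\gamma+\e/2}$, Markov's inequality shows that for $R=2^aR_0$ with $a\ge0$,
\[
\mathbb P(\|B_j\|>\eta/2)\le C_q\,2^{a(d-q)}R_0^d\,\ell^{-q\e/2}\le C_q'\,2^{a(d-q)},
\]
provided $q$ is large. Now let $R$ be the first of the numbers $R_0,2R_0,4R_0,\dots$ for which $\|B_1\|,\|B_2\|\le\eta/2$, both for $H$ and for $H^{(0)}$. Taking $q>d+4$ gives the moment bound.

On finitely supported vectors, which form a core, $(H-z)\omega^{-j}=\omega^{-j}(H+B_j-z)$. Therefore $\omega^jG\omega^{-j}=(H+B_j-z)^{-1}$, which has norm at most $2/\eta$. The same argument applies to $\bar z$ and to $H^{(0)}$. Taking adjoints gives the negative values of $j$.

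If $\phi$ is supported in $\{|x|\le L\}$, where $\omega=1$, then the resolvent identity gives $\omega^2G\phi=G\phi-GB_2\,\omega^2G\phi$. Hence $\|\omega^2G\phi\|\le2\|G\phi\|$. The range of $\Delta$ consists of such vectors $G\phi$, so the orthogonal projection $P$ onto it satisfies $\|\omega^2P\|\le2$. Likewise, the projection $P'$ onto the range of $\Delta^*$ satisfies $\|\omega^2P'\|\le2$. Writing $\Delta=P\Delta P'$ proves the second bound in \eqref{CT}.
\end{proof}

\subsection{Proof of \eqref{b2}}

The moment bound follows from $\sum_x|x|^4|G_{x0}|^2\le R^4\|\omega^2G\delta_0\|^2\le4R^4/\eta^2$.

Fix a unit vector $v$. Let $\nabla$ denote the derivative in $p$ along $v$, and let $X$ be multiplication by $v\cdot x$, so that $\nabla U_p=\ii XU_p$. Let $F$ be a product of $i\le3$ factors, each equal to $G$ or $G_p^*$. We claim that
\begin{equation}\label{der}
\tn{\nabla^jF}\le C_b\,\ell^{j(\gamma+\e)}\eta^{-i},\qquad j=0,1,2 .
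\end{equation}

By \eqref{CT}, the resolvents preserve the domains of $\omega$ and $\omega^2$. So the entries of $F$ are twice continuously differentiable in $p$. After telescoping, $\nabla^j(F-F^{(0)})$ is a sum of boundedly many products. Each product contains one factor $\Delta$ or $\Delta^*$, $i-1$ resolvents, $j$ copies of $X$, and some diagonal unitaries.

Write each $X$ as $R\omega$ times a diagonal contraction, and move the factors $\omega$ toward $\Delta$ or $\Delta^*$. Every resolvent that is crossed gets conjugated by a power of $\omega$ between $-2$ and $2$. So \eqref{CT} gives $\|\nabla^j(F-F^{(0)})\|_1\le CR^j\eta^{-i}$. Moving the weights toward $\delta_0$ instead gives $\|\nabla^jF\delta_0\|\le CR^j\eta^{-i}$. The moment bound on $R$ now proves \eqref{der}.

Next we write each term of \eqref{Edef} in the form \eqref{bil}, and differentiate twice. The sum over $y$ is finite, and the bounds just proved justify differentiating under the expectations. A derivative of $e^{\ii p\cdot y}$ costs at most $L\le C\ell^{\gamma}$. Each term contains four resolvents in total, so \eqref{bil2} and \eqref{der} give
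\[
|\nabla^2\cE(p)|\le C_b\,\ell^{2(\gamma+\e)}\eta^{-4}.
\]
Put $\beta:=\min\{\alpha,2\}$. Taylor's formula and \eqref{b1} yield
\[
\Big|\frac{\cE(p)+\cE(-p)}2-\cE(0)\Big|\le C_b\,\eta^{-4}\min\big\{1,|p|^2\ell^{2(\gamma+\e)}\big\}\le C_b\,\eta^{-4}|p|^\beta\ell^{\beta(\gamma+\e)} .
\]
Finally, $\beta\gamma\le2\alpha$, and $|p|^\beta\le Cw(p)$ for $|p|\le1$. This completes the proof of Lemma \ref{lem:self}. \qed

\section{Proof of the main results}\label{sec:main}

We return to the operator $H$ and its resolvent $G(E+\ii\eta)$. When $\alpha>2$, the matrix $D(E)$ of Theorem \ref{thm:T} is an almost everywhere limit of Borel functions on $\{\rho>0\}$. We choose a positive definite Borel version on all of $\R$.

\begin{proof}[Proof of \eqref{kubo}]
Fix $\eta$ and let $h\downarrow0$. By Fatou's lemma and the inequality $1-\cos y\le y^2/2$,
\[
\frac{\psi(hk)}{h^2}=\frac{\wh T(0)-\wh T(hk)}{h^2\,\wh T(0)\wh T(hk)}\ \longrightarrow\
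\frac{\eta^2}{2(\im m)^2}\sum_x(k\cdot x)^2\,\E|G_{x0}|^2 \ \in[0,\infty].
\]
The joint limit in Theorem \ref{thm:T}(a) controls this iterated limit. Since $\im m\to\pi\rho(E)$, we obtain \eqref{kubo}.
\end{proof}

\begin{proof}[Proof of \eqref{clt} and Theorem \ref{thm:levy}]
For \eqref{clt}, put $p_t=k/\sqrt t$ and $\Gamma(E)=k\cdot D(E)k$. For Theorem \ref{thm:levy}, put $\Gamma(E)=2\pi\rho(E)\kappa$. Define
\[
\Phi^\infty_v:=\int e^{-v\Gamma(E)}\mu(\dd E),\qquad v\ge0 .
\]
We have to show that $\Phi_t(p_t)\to\Phi_1^\infty$ in $L^1(\mathbb P)$.

\medskip\noindent\textbf{Laplace transforms.}
Fix $u>0$ and let $\eta=u/(2t)$. Then $w(p_t)\le K\eta$ for some $K$ and all large $t$. Plancherel's theorem gives
\begin{equation}\label{planch}
u\int_0^\infty e^{-uv}\Phi_{vt}(p_t)\,\dd v=\frac1\pi\int\eta f(p_t)\,\dd E .
\end{equation}
By \eqref{psi} and parts (a) and (b) of Theorem \ref{thm:T}, for almost every $E$ with $\rho(E)>0$,
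\[
\frac{\wh T(p_t)}{\wh T(0)}=\frac1{1+\psi(p_t)\im m/\eta}\ \longrightarrow\ g(E):=\frac{u}{u+\Gamma(E)} .
\]
By part (c), the quantity $\E|\eta f(p_t)-g(E)\im G_{00}|$ tends to zero for these $E$. It is always bounded by $2\im m$, which converges to $2\pi\rho$ almost everywhere and in $L^1(\dd E)$. So it also tends to zero almost everywhere on $\{\rho=0\}$, and its integral over $E$ tends to zero.

Let $g_\eta$ be the Poisson integral of $g$. Then $\pi^{-1}\int g\im G_{00}\,\dd E=\int g_\eta\,\dd\mu$, and
\[
\E\int|g_\eta-g|\,\dd\mu=\int|g_\eta-g|\,\rho\,\dd E\to0 .
\]
Hence \eqref{planch} converges in $L^1(\mathbb P)$ to $\int g\,\dd\mu=u\int_0^\infty e^{-uv}\Phi_v^\infty\dd v$.

The functions $e^{-uv}$ with $u>0$ span a dense subspace of $L^1(0,\infty)$, and $|\Phi|\le1$. Therefore, for every $\delta>0$,
\begin{equation}\label{window}
\frac1\delta\int_1^{1+\delta}\Phi_{vt}(p_t)\,\dd v\ \longrightarrow\ \frac1\delta\int_1^{1+\delta}\Phi^\infty_v\,\dd v\qquad\text{in }L^1(\mathbb P).
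\end{equation}

\medskip\noindent\textbf{Removing the time average.}
Let $Z_a:=U_{p_t}^*e^{\ii aH}U_{p_t}e^{-\ii aH}$. This is a covariant unitary operator, and $(Z_a)_{00}=\Phi_a(p_t)$. By cyclicity, $\tau(Z_{a'}^*Z_a)=\tau(Z_{a-a'})$. So $a\mapsto\tau(Z_a)$ is positive definite, and Bochner's theorem gives a probability measure $\varpi_t$ with $\tau(Z_{vt})=\int e^{\ii vy}\varpi_t(\dd y)$. For $|v-1|\le\delta$,
\[
\E|\Phi_{vt}(p_t)-\Phi_t(p_t)|^2\le\|Z_{vt}-Z_t\|_\tau^2=2\int\big[1-\cos((v-1)y)\big]\varpi_t(\dd y)
\le8\int\frac{\delta^2y^2}{1+\delta^2y^2}\,\varpi_t(\dd y).
\]
The last integral equals one minus the real part of the expectation of \eqref{planch} at $u=1/\delta$. As $t\to\infty$, it therefore converges to
\[
\int\frac{\delta\,\Gamma(E)}{1+\delta\,\Gamma(E)}\,\rho(E)\,\dd E,
\]
which tends to zero with $\delta$. Since $\Phi^\infty_v$ is bounded and continuous in $v$, letting $t\to\infty$ and then $\delta\downarrow0$ in \eqref{window} completes the proof.
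\end{proof}

\end{document}
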